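\documentclass{amsart}

\usepackage{amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\Creg}{\mathcal C_{\rm reg}}
\newcommand{\Dreg}{\mathcal D_{\rm reg}}
\newcommand{\cH}{\mathcal H}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\bone}{\beta_1^{(2)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}
\title[Bounded cohomology and the first $\ell^2$-Betti number]{Second bounded cohomology of groups with a positive first $\ell^2$-Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

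\begin{abstract}
We prove that every countable group with a positive first $\ell^2$-Betti number has non-zero second bounded cohomology with coefficients in the regular representation. Hence, Thom's class $\Dreg$ is contained in the class $\Creg$ of Monod and Shalom.

In fact, the second bounded cohomology of such a group is infinite-dimensional with trivial real coefficients, and with coefficients in any reflexive or separable dual module in which the largest finite normal subgroup fixes a non-zero vector. No finiteness condition is needed, and the group may be a torsion group. The classes are cup products of harmonic $\ell^2$-cocycles. They are bounded because of the matrix-tree theorem.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction} \label{intro}

This note compares two cohomological ways of saying that a countable group $G$ is negatively curved. One is the positivity of the first $\ell^2$-Betti number $\bone(G)$. The other is the non-vanishing of the bounded cohomology group $H^2_b(G,\ell^2G)$. Our general references for the two theories are the books of L\"uck \cite{lueck} and Monod \cite{monod}.

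The groups with $H^2_b(G,\ell^2G)\neq 0$ form the class $\Creg$, on which Monod and Shalom \cite{ms1,ms2} built their rigidity theory for orbit equivalence. Thom \cite{thom} connected the two conditions by means of quasi-1-cocycles and introduced a second class $\Dreg$, which contains all groups with $\bone(G)>0$. He raised the problem of comparing the two classes, and expected in particular that a positive first $\ell^2$-Betti number should force a group to lie in $\Creg$; see also \cite{hullosin,osin15}. We prove this implication for all countable groups, and with it the inclusion $\Dreg\subset\Creg$. The proof is not tied to the regular representation. It also shows that
$$\bone(G)>0 \quad\Longrightarrow\quad \dim H^2_b(G,\R)=\infty .$$

To our knowledge, the cases in the literature all come from actions on negatively curved spaces. The second bounded cohomology of an acylindrically hyperbolic group is infinite-dimensional for real, regular and many other coefficients, by work of Hamenst\"adt \cite{ham}, Hull-Osin \cite{hullosin} and Bestvina-Bromberg-Fujiwara \cite{bbf}. Osin \cite{osin15} showed that a group with $\bone(G)>0$ is acylindrically hyperbolic if it is finitely presented and maps onto $\Z$. This route is closed in general, since there are finitely generated torsion groups with a positive first $\ell^2$-Betti number \cite{osin09,lueckosin}. We use the spanning trees of finite pieces of the group instead. The group acts on none of these trees, but the average of their median cocycles has a limit which is equivariant.
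\medskip

Here is the plan of the paper. Section \ref{trees} contains an inequality for voltages in an arbitrary electrical network. In Section \ref{area} we deduce from it that the alternating cup products of a dense family of harmonic $\ell^2$-cocycles are bounded. In Section \ref{nonvan} we show that these products give many independent bounded classes, and prove the main theorem. The last section contains the inclusion $\Dreg\subset\Creg$, a vanishing theorem for $\bone$ under weak forms of bounded generation, and an extension of the theorem of Bestvina-Bromberg-Fujiwara to all reflexive coefficients.

\vspace{0.2cm}

All groups are countable and discrete. A \emph{Banach $G$-module} is a complex Banach space on which $G$ acts by linear isometries; statements about real modules follow by complexification. The group acts on $\ell^pG$ by left translation. The group von Neumann algebra $LG$ acts on $\ell^2G$ from the right, and $\dim_{LG}$ is L\"uck's dimension function. We have $\bone(G)=\dim_{LG}H^1(G,\ell^2G)$ by \cite[Section 2]{petthom}.

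\begin{definition}
A Banach $G$-module is \emph{admissible} if it is the dual of a Banach $G$-module and has the Radon-Nikod\'ym property.
\end{definition}

Reflexive modules and separable dual modules are admissible \cite[Ch.~III]{du}. This covers all unitary representations and $\ell^pG$ for $1\leq p<\infty$. The Radon-Nikod\'ym property enters only through the fact that uniformly bounded martingales in such a space converge in $L^1$, see \cite[Ch.~V]{du}.

We work with homogeneous cochains. Thus, $H^*(G,E)$ is the cohomology of the complex of equivariant maps $G^{k+1}\to E$ with the simplicial coboundary $d$, and $H^*_b(G,E)$ is the cohomology of the subcomplex of bounded maps. We write $EH^2_b(G,E)$ for the kernel of the comparison map $H^2_b(G,E)\to H^2(G,E)$.

\begin{definition}[\cite{thom}]
A \emph{quasi-1-cocycle} is a 1-cochain whose coboundary is bounded, and $QH^1(G,E)$ is the space of quasi-1-cocycles modulo the bounded ones. The class $\Dreg$ consists of the groups with $\dim_{LG}QH^1(G,\ell^2G)\neq0$.
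\end{definition}

By \cite[Section 1]{thom}, the coboundary induces an exact sequence of $LG$-modules
\begin{equation} \label{sequence}
0\to H^1(G,\ell^2G)\to QH^1(G,\ell^2G)\to EH^2_b(G,\ell^2G)\to0 .
\end{equation}
Our main result says, among other things, that the last term has infinite dimension as soon as the first one has positive dimension.

\begin{theorem} \label{main}
Let $G$ be a countable group with $\bone(G)\in(0,\infty]$. Then $G$ has a largest finite normal subgroup $N$, and the following hold.
\begin{enumerate}
\item[(i)] $H^2_b(G,E)$ is infinite-dimensional for every admissible module $E$ with $E^N\neq0$. In particular, $H^2_b(G,\R)$ and $H^2_b(G,\ell^pG)$, $1\leq p<\infty$, are infinite-dimensional.
\item[(ii)] $\dim_{LG}EH^2_b(G,\ell^2G)=\infty$. In particular,
$$\dim_{LG}QH^1(G,\ell^2G)=\dim_{LG}H^2_b(G,\ell^2G)=\infty .$$
\end{enumerate}
\end{theorem}

Neither assumption on $E$ can be omitted. Bounded cohomology vanishes if $E^N=0$, and $H^2_b(G,\ell^\infty G)=0$ for every group $G$, see \cite{monod}.

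\section{Voltages and random spanning trees} \label{trees}

A \emph{network} is a countable set $X$ with a symmetric function $c\colon X\times X\to[0,\infty)$, such that the pairs $\{p,q\}$ with $p\neq q$ and $c(p,q)>0$ are the edges of a connected graph on $X$. The graph need not be locally finite. Let $D(X)$ be the space of complex functions on $X$, modulo constants, which have finite norm for the inner product
$$\langle f,f'\rangle=\frac12\sum_{p,q\in X}c(p,q)\,(f(q)-f(p))\,\overline{(f'(q)-f'(p))}.$$
Summing along a path from $x$ to $y$ shows that $f\mapsto f(y)-f(x)$ is a bounded functional. It follows that $D(X)$ is a Hilbert space.

\begin{definition}
For $x,y\in X$, the \emph{voltage} $v_{xy}\in D(X)$ is defined by
$$\langle f,v_{xy}\rangle=f(y)-f(x)\qquad\text{for all }f\in D(X).$$
\end{definition}

Note that $v_{xy}$ is real-valued and that $v_{xy}+v_{yz}=v_{xz}$. In the language of \cite[Ch.~9]{lp}, it is the potential of the free unit current between $x$ and $y$. The next lemma is standard, and we recall its proof.

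\begin{lemma} \label{voltage}
Each $v_{xy}$ is a bounded function. Moreover, let $X_1\subset X_2\subset\cdots$ be finite connected subsets with union $X$, and let $v^n_{xy}$ be the voltages of the networks $X_n$. Then $\langle v^n_{xy},v^n_{pq}\rangle\to\langle v_{xy},v_{pq}\rangle$ for all $x,y,p,q\in X$.
\end{lemma}
\begin{proof}
Put $v=v_{xy}$, so that $v(y)-v(x)=\|v\|^2$. Let $v'$ be the truncation of $v$ at the levels $v(x)$ and $v(y)$. Then $\|v'\|\leq\|v\|$ and $\langle v',v\rangle=\|v\|^2$. Hence $v'=v$, and $v$ is bounded.

Now let $v$ be a real linear combination of voltages, and let $v^n$ be the same combination in $X_n$, for large $n$. By polarization it suffices to show that $\|v^n\|\to\|v\|$. All these vectors represent the same finitely supported functional $\ell$. The restriction maps $D(X)\to D(X_{n+1})\to D(X_n)$ are contractions, so $\|v^n\|$ decreases to a limit $r\geq\|v\|$. Normalize the $v^n$ to vanish at a fixed point. They are then bounded at each point, and a subsequence converges pointwise to a function $f$. Fatou's lemma gives $\|f\|\leq r$, and thus $r^2=\lim\ell(v^n)=\ell(f)\leq r\|v\|$.
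\end{proof}

For two functions $f,f'$ on $X$ we put
\begin{equation} \label{wedge}
(f\wedge f')(x,y,z)=\det\begin{pmatrix}1&1&1\\ f(x)&f(y)&f(z)\\ f'(x)&f'(y)&f'(z)\end{pmatrix}.
\end{equation}
For real functions, this is twice the signed area of the triangle whose vertices are the images of $x,y,z$ under $(f,f')\colon X\to\R^2$. For $f,f'\in D(X)$ we have
\begin{equation} \label{gram}
(f\wedge f')(x,y,z)=\langle f,v_{xy}\rangle\langle f',v_{xz}\rangle-\langle f,v_{xz}\rangle\langle f',v_{xy}\rangle .
\end{equation}
In particular, there is a reciprocity law
\begin{equation} \label{recip}
(v_{pq}\wedge v_{pr})(x,y,z)=(v_{xy}\wedge v_{xz})(p,q,r).
\end{equation}
Everything that follows rests on the next inequality.

\begin{theorem} \label{ineq}
For every network $(X,c)$ and all $x,y,z\in X$,
$$\sum_{p,q,r\in X}c(p,q)\,c(p,r)\,\bigl|(v_{xy}\wedge v_{xz})(p,q,r)\bigr|\leq6 .$$
\end{theorem}
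\begin{proof}
By \eqref{gram}, Lemma \ref{voltage} and Fatou's lemma, we may assume that $X$ is finite. We may also assume that $x,y,z$ are distinct, and we only need to consider distinct $p,q,r$ such that $\{p,q\}$ and $\{p,r\}$ are edges.

Orient the edges arbitrarily. Let $\partial$ be the incidence matrix with the row of $x$ removed. Its column at the edge $(p,q)$ is the restriction of $\delta_q-\delta_p$ to $X\setminus\{x\}$. Let $C$ be the diagonal matrix of the numbers $c(p,q)$, and put $L=\partial C\partial^{\top}$. If we normalize functions to vanish at $x$, then $L$ is the matrix of the inner product of $D(X)$. Hence $v_{xy}=L^{-1}\delta_y$ and $v_{xz}=L^{-1}\delta_z$. Let $A$ be the matrix with the two columns $\delta_y,\delta_z$, and put $I=C\partial^{\top}L^{-1}A$. The row of $I$ at the edge $(p,q)$ is
\begin{equation} \label{row}
c(p,q)\,\bigl(v_{xy}(q)-v_{xy}(p),\ v_{xz}(q)-v_{xz}(p)\bigr).
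\end{equation}

For a set $T$ of $|X|-1$ edges, let $\partial_T$ consist of the corresponding columns of $\partial$, and let $c(T)$ be the product of the values of $c$ on $T$. Recall that $\det\partial_T=\pm1$ if $T$ is a spanning tree, and $\det\partial_T=0$ otherwise. For a spanning tree $T$, let $I_T$ be the matrix $\partial_T^{-1}A$, extended by zero rows at the edges outside $T$. Since $\partial I_T=A$, its columns are the signed indicator functions of the paths in $T$ from $x$ to $y$ and from $x$ to $z$.

Let $R$ be any matrix with two rows and with columns indexed by the edges. We compute $\det\bigl((\partial+tAR)C\partial^{\top}\bigr)$ once directly and once by the Cauchy-Binet formula. Using $\det(1+UU')=\det(1+U'U)$ on both sides, we obtain
$$\det L\cdot\det(1+tRI)=\sum_T c(T)\det(1+tRI_T),$$
where $T$ runs through the spanning trees. The constant terms show that the numbers $\pi(T)=c(T)/\det L$ form a probability distribution. The coefficients of $t^2$ show that
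\begin{equation} \label{kirchhoff}
\det(RI)=\sum_T\pi(T)\det(RI_T).
\end{equation}

Now let $R=R_{pqr}$ select the rows of the edges $(p,q)$ and $(p,r)$, with a sign where the chosen orientation is the opposite one. By \eqref{row},
$$\det(R_{pqr}I)=c(p,q)\,c(p,r)\,(v_{xy}\wedge v_{xz})(p,q,r).$$
In view of \eqref{kirchhoff}, it remains to show that $\sum_{p,q,r}|\det(R_{pqr}I_T)|\leq6$ for every spanning tree $T$.

The determinant vanishes unless both edges belong to $T$. If they do, let $B_q$ and $B_r$ be the components of $T\setminus\{p\}$ which contain $q$ and $r$. They are disjoint, and
$$\det(R_{pqr}I_T)=(1_{B_q}\wedge1_{B_r})(x,y,z).$$
This equals $\pm1$ if one of the points $x,y,z$ lies in $B_q$, one in $B_r$ and one in neither. In all other cases two columns in \eqref{wedge} agree, and it equals $0$. In the first case $p$ is the median of $x,y,z$ in $T$, and $q,r$ are among the at most three neighbours of $p$ which lead towards $x$, $y$ or $z$. This leaves at most six triples $(p,q,r)$.
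\end{proof}

\begin{remark}
Identity \eqref{kirchhoff} is the analogue for two currents of Kirchhoff's description of a current as an average of paths in trees. It is a form of the all minors matrix-tree theorem \cite{chaiken}. The median of three points in a planar random spanning tree was studied through determinants by Kenyon \cite{kenyon}. The relation between random spanning forests and the first $\ell^2$-Betti number is due to Lyons, see \cite[Ch.~10]{lp}, and was applied to unitarizability by Epstein-Monod \cite{em}.
\end{remark}

\section{Harmonic functions and area cocycles} \label{area}

In this section, $G$ is a non-amenable group with $H^1(G,\ell^2G)\neq0$. We fix a map $b\colon G\to\ell^2G$ with $b(gs)=b(g)+gb(s)$ which is not of the form $b(g)=g\xi-\xi$ with $\xi\in\ell^2G$. We also fix a symmetric probability measure $\mu$ on $G$ such that
$$\mu(s)>0\ \text{ for all }s\in G,\qquad\text{and}\qquad\sum_{s\in G}\mu(s)\|b(s)\|_2^2<\infty .$$
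We turn $G$ into a network by setting $c(x,y)=\mu(x^{-1}y)$. The group acts unitarily on $D(G)$ by $(gf)(x)=f(g^{-1}x)$, and $gv_{xy}=v_{gx,gy}$. Put $(Pf)(x)=\sum_s\mu(s)f(xs)$, and call $f$ \emph{harmonic} if $Pf=f$. We use the same word for bounded functions with values in a Banach space. Let $\cH\subset D(G)$ be the invariant subspace of harmonic functions. The following description is well known, compare \cite{bv}.

\begin{lemma} \label{royden}
There is an orthogonal decomposition $D(G)=\ell^2G\oplus\cH$, and $\cH\neq0$. If $f=\xi+h$ with $\xi\in\ell^2G$ and $h$ harmonic, then $P^nf\to h$ pointwise.
\end{lemma}
\begin{proof}
Let $f\in D(G)$. By the Cauchy-Schwarz inequality, $Pf$ is well defined and $f-Pf\in\ell^2G$. Summation by parts gives $\langle f,\xi\rangle=\langle f-Pf,\xi\rangle_{\ell^2G}$ for $\xi\in\ell^2G$, so $\cH$ is the orthogonal complement of $\ell^2G$. Since $G$ is non-amenable, $P$ has norm less than $1$ on $\ell^2G$ by Kesten's theorem \cite{kesten}. Hence there is $\xi\in\ell^2G$ with $\xi-P\xi=f-Pf$. Then $h=f-\xi$ is harmonic, and $P^nf=h+P^n\xi\to h$.

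Finally, consider $f(x)=b(x)(e)$. We have $f(xs)-f(x)=b(s)(x^{-1})$, so $f\in D(G)$ by the choice of $\mu$. If $f$ were the sum of a constant and some $\xi\in\ell^2G$, we would have $b(s)=s\check\xi-\check\xi$ with $\check\xi(x)=\xi(x^{-1})$. Therefore $\cH\neq0$.
\end{proof}

Let $h_{xy}$ be the projection of $v_{xy}$ to $\cH$, and let $V\subset\cH$ be the linear span of all $h_{xy}$. Since $h_{xy}=h_{ey}-h_{ex}$, it is spanned by the vectors $h_{es}$, $s\in G$. A harmonic function which is orthogonal to $V$ is constant, so $V$ is dense in $\cH$. By Lemmas \ref{voltage} and \ref{royden}, the elements of $V$ are bounded functions.

Every $f\in D(G)$ defines a homogeneous 1-cocycle $b_f\colon G^2\to\ell^2G$ by
$$b_f(x,y)(g)=f(g^{-1}y)-f(g^{-1}x)=\langle gf,v_{xy}\rangle .$$
Indeed, the definition of the norm of $D(G)$ gives
\begin{equation} \label{bessel}
\|b_f(x,y)\|_2^2\leq\frac{2\,\|f\|^2}{\mu(x^{-1}y)} .
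\end{equation}

\begin{definition}
The \emph{area cocycle} of $f,f'\in D(G)$ is the map $\omega_{f,f'}\colon G^3\to\ell^1G$ given by
$$\omega_{f,f'}(x,y,z)=b_f(x,y)\,b_{f'}(x,z)-b_f(x,z)\,b_{f'}(x,y),$$
where the products are pointwise.
\end{definition}

Up to a constant factor, this is the alternation of the cup product of $b_f$ and $b_{f'}$. By \eqref{gram},
\begin{equation} \label{omega}
\omega_{f,f'}(x,y,z)(g)=(gf\wedge gf')(x,y,z)=(f\wedge f')(g^{-1}x,g^{-1}y,g^{-1}z).
\end{equation}
Hence $\omega_{f,f'}$ is equivariant and alternating. Expanding \eqref{wedge} along the first row shows that $\omega_{f,f'}=d\alpha_{f,f'}$, where
\begin{equation} \label{primitive}
\alpha_{f,f'}(x,y)(g)=f(g^{-1}x)\,b_{f'}(x,y)(g)-f'(g^{-1}x)\,b_f(x,y)(g)
\end{equation}
for any choice of representatives of $f$ and $f'$. In particular, $\omega_{f,f'}$ is a cocycle. The point of the next theorem is that it can be bounded although $b_f$ and $b_{f'}$ are not.

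\begin{theorem} \label{bounded}
Let $h,h'\in V$. Then $\omega_{h,h'}\colon G^3\to\ell^1G$ is bounded, and it is harmonic in each of its three variables. Regarded as a cocycle with values in $\ell^2G$, it is the coboundary of a quasi-1-cocycle.
\end{theorem}
\begin{proof}
By bilinearity, it suffices to prove boundedness for $h=h_{es}$ and $h'=h_{et}$. Put $f=v_{es}$ and $f'=v_{et}$. By \eqref{omega} and the reciprocity law \eqref{recip},
$$\omega_{f,f'}(x,y,z)(g)=(v_{g,gs}\wedge v_{g,gt})(x,y,z)=(v_{xy}\wedge v_{xz})(g,gs,gt).$$
The triples $(g,gs,gt)$, $g\in G$, are distinct, and $c(g,gs)\,c(g,gt)=\mu(s)\mu(t)$. Thus, Theorem \ref{ineq} yields
\begin{equation} \label{bound}
\|\omega_{f,f'}(x,y,z)\|_1\leq\frac{6}{\mu(s)\mu(t)}\qquad\text{for all }x,y,z\in G.
\end{equation}
The functions $f,f'$ are bounded, and the determinant \eqref{wedge} is linear in each column. Hence
$$\omega_{P^nf,P^nf'}(x,y,z)=\sum_{s_1,s_2,s_3\in G}\mu^{*n}(s_1)\,\mu^{*n}(s_2)\,\mu^{*n}(s_3)\ \omega_{f,f'}(xs_1,ys_2,zs_3),$$
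and this cocycle obeys the bound \eqref{bound} as well. By Lemma \ref{royden} and Fatou's lemma, so does $\omega_{h,h'}$.

Linearity in the columns also shows that $\omega_{h,h'}$ is harmonic in each variable. Finally, $h$ and $h'$ are bounded functions, so the equivariant cochain $\alpha_{h,h'}$ of \eqref{primitive} takes values in $\ell^2G$. Its coboundary is bounded in $\ell^1G$, and hence in $\ell^2G$.
\end{proof}

\begin{remark}
If one uses the Cayley tree of a free group as the network, the area cocycles of voltages across adjacent edges are components of the median cocycle of Monod-Shalom \cite{ms1}. They are $\ell^1$-valued versions of the coboundaries of Brooks' counting functions \cite{brooks} for words of length two. In general, \eqref{kirchhoff} exhibits $\omega_{f,f'}$ as a limit of averages of median cocycles. The random trees themselves may become disconnected in the limit. This does no harm, since the averages depend only on the voltages.
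\end{remark}

\section{Non-vanishing and dimension theory} \label{nonvan}

We keep the notation of Section \ref{area}. For separable coefficients, the next lemma is a form of the double ergodicity of the Poisson boundary, due to Burger-Monod \cite{bm} and Kaimanovich \cite{kai}. We give a direct martingale proof.

\begin{lemma} \label{harmonic}
Let $E$ be an admissible module. Let $\omega\colon G^3\to E$ be a bounded, equivariant and alternating cocycle which is harmonic in each variable. If the class of $\omega$ in $H^2_b(G,E)$ is zero, then $\omega=0$.
\end{lemma}
\begin{proof}
Write $\omega=d\alpha_0$ with $\alpha_0$ bounded and equivariant. Since $\omega$ is alternating, we may replace $\alpha_0(x,y)$ by $\frac12(\alpha_0(x,y)-\alpha_0(y,x))$ and assume that $\alpha_0$ is alternating. Let $\alpha_n$ be obtained from $\alpha_0$ by applying $\frac1n(P+\dots+P^n)$ in both variables. Then $d\alpha_n$ is obtained from $\omega$ by applying this operator in all three variables, so $d\alpha_n=\omega$. Applying $P$ in one variable changes $\alpha_n$ by at most $2\|\alpha_0\|_\infty/n$.

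Let $\alpha$ be a cluster point of $(\alpha_n)$ for pointwise weak-$*$ convergence. The action of $G$ is continuous for this topology, and so is $P$ on uniformly bounded sets of functions. Hence $\alpha$ is bounded, equivariant, alternating and harmonic in each variable, and $d\alpha=\omega$. We show that $\alpha=0$.

Let $(x_n)$ and $(y_n)$ be independent random walks with step distribution $\mu$, starting at $e$. Then
$$\alpha(x_0,y_0),\ \alpha(x_1,y_0),\ \alpha(x_1,y_1),\ \alpha(x_2,y_1),\ \dots$$
is a uniformly bounded martingale in $E$. It converges in $L^1$, so its increments tend to zero in $L^1$. Since $\mu$ is symmetric, $z_n=x_n^{-1}y_n$ has distribution $\mu^{*2n}$. Using first equivariance and then harmonicity in the second variable, we get
\begin{align*}
\Ex\,\|\alpha(x_{n+1},y_n)-\alpha(x_n,y_n)\|
&=\sum_{s\in G}\mu(s)\,\Ex\,\|\alpha(s,z_n)-\alpha(e,z_n)\|\\
&\geq\sum_{s\in G}\mu(s)\,\|\alpha(s,e)-\alpha(e,e)\| .
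\end{align*}
The right hand side does not depend on $n$, so it vanishes. Thus $\alpha(s,e)=\alpha(e,e)=0$ for all $s\in G$, and $\alpha=0$ by equivariance.
\end{proof}

If $h,h'\in V$ are linearly independent, then $h\wedge h'\neq0$. So Theorem \ref{bounded} and Lemma \ref{harmonic} already produce non-zero classes with coefficients in $\ell^2G$. For other coefficients we have to sum over $G$, and must exclude cancellation. The next lemma does this for all modules at once. We extend cochains linearly to finite linear combinations of triples.

\begin{lemma} \label{orth}
Assume that all non-trivial conjugacy classes of $G$ are infinite. Then there is $n\in\N$ with the following property. For every $m\in\N$ there are
$$h_1,\dots,h_n,\ h'_1,\dots,h'_m\in V$$
and finite linear combinations $\sigma_{aj}$ of elements of $G^3$, for $a\leq n$ and $j\leq m$, such that the functions
$$\phi_{ij}=\sum_{a=1}^n\omega_{h_a,h'_i}(\sigma_{aj})\in\ell^1G$$
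satisfy $\|\phi_{jj}-\delta_e\|_1\leq\frac1{2m}$ for all $j$, and $\|\phi_{ij}\|_1\leq\frac1{2m}$ for all $i\neq j$.
\end{lemma}
\begin{proof}
For $f,k\in\cH$, let $[f,k]$ be the function $g\mapsto\langle gf,k\rangle$ on $G$. Note that $[f,k]$ and $[k,f]$ have the same $\ell^2$-norm. Call $k$ a \emph{Bessel vector} if $f\mapsto[f,k]$ is a bounded operator from $\cH$ to $\ell^2G$. Since $[f,h_{xy}]=b_f(x,y)$, all elements of $V$ are Bessel vectors by \eqref{bessel}. Put
$$\Omega(f,f';k,k')=[f,k]\,[f',k']-[f,k']\,[f',k].$$
We use two properties of this expression.
\begin{enumerate}
\item[(a)] If $k,k'$ are Bessel vectors, then $\Omega$ is a continuous function of $(f,f')\in\cH^2$ with values in $\ell^1G$. The same holds with the roles of the two pairs exchanged. This is the Cauchy-Schwarz inequality.
\item[(b)] If $k,k'\in V$, then there is a finite linear combination $\sigma$ of triples such that $\Omega(f,f';k,k')=\omega_{f,f'}(\sigma)$ for all $f,f'\in\cH$. This holds because $\Omega(f,f';h_{es},h_{et})=\omega_{f,f'}(e,s,t)$.
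\end{enumerate}

Let $\rho$ be the right regular representation, $(\rho(g)\xi)(x)=\xi(xg)$, and let $M$ be its commutant. By the assumption on conjugacy classes, $M$ is a ${\rm II}_1$-factor; let $\tau$ be its trace. For $0\neq k\in V$, the operator $f\mapsto[f,k]$ is a non-zero intertwiner from $\cH$ to $\rho$. By polar decomposition, we can identify a subrepresentation of $\cH$ with the restriction of $\rho$ to $p\,\ell^2G$, for a non-zero projection $p\in M$. For $u\in pM$, the vector $u\delta_e$ is a Bessel vector. Indeed, $[f,u\delta_e]=u^*f$ for $f\in p\,\ell^2G$, and $[f,u\delta_e]=0$ for $f$ in the orthogonal complement of $p\,\ell^2G$ in $\cH$.

Fix $n$ with $2/n\leq\tau(p)$, and orthogonal projections $p_1,p_2\leq p$ of trace $1/n$. There are partial isometries $u_1,\dots,u_n\in M$ with $u_au_a^*=p_1$ and $\sum_au_a^*u_a=1$. The Bessel vectors $\xi_a=u_a\delta_e$ satisfy
$$\sum_{a=1}^n[\xi_a,\xi_a]=\sum_{a=1}^nu_a^*u_a\delta_e=\delta_e .$$
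Given $m$, choose orthonormal vectors $\eta_1,\dots,\eta_m$ in the infinite-dimensional space $p_2M\delta_e$. They are Bessel vectors too. The invariant subspaces $p_1\ell^2G$ and $p_2\ell^2G$ are orthogonal, so $[\xi_a,\eta_j]=0$. Therefore
$$\sum_{a=1}^n\Omega(\xi_a,\eta_i;\xi_a,\eta_j)=\sum_{a=1}^n[\xi_a,\xi_a]\,[\eta_i,\eta_j]=\langle\eta_i,\eta_j\rangle\,\delta_e .$$

Now we approximate twice, using (a) and the density of $V$. First we replace $\xi_a,\eta_i$ in the first two arguments by nearby vectors $h_a,h'_i\in V$. These are Bessel vectors, so we can then replace $\xi_a,\eta_j$ in the last two arguments by nearby vectors $k_a,k'_j\in V$. We arrange that each of the $m^2$ sums changes by at most $\frac1{2m}$ in $\ell^1G$. Finally, we let $\sigma_{aj}$ be the combination which (b) assigns to $k_a,k'_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By a theorem of Cheeger-Gromov \cite{cg}, all $\ell^2$-Betti numbers vanish for a group with an infinite amenable normal subgroup. Since $G$ is infinite, it is non-amenable. Moreover, the elements with a finite conjugacy class form an amenable normal subgroup $N$, which therefore is finite. It contains every finite normal subgroup, and all non-trivial conjugacy classes of $G/N$ are infinite.

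Assume first that $N$ is trivial. We will only use that $G$ is non-amenable, that its non-trivial conjugacy classes are infinite, and that $H^1(G,\ell^2G)\neq0$. Let $E$ be an admissible module. For $\phi\in\ell^1G$ and $\zeta\in E$, put $\phi\cdot\zeta=\sum_g\phi(g)\,g\zeta$. The map $\phi\mapsto\phi\cdot\zeta$ is equivariant, and $\|\phi\cdot\zeta\|\leq\|\phi\|_1\|\zeta\|$. Let $m\in\N$ be arbitrary, and take the data of Lemma \ref{orth}. For $\zeta_1,\dots,\zeta_m\in E$ and $a\leq n$, define
$$\omega_a(x,y,z)=\sum_{i=1}^m\omega_{h_a,h'_i}(x,y,z)\cdot\zeta_i .$$
By Theorem \ref{bounded}, this is a bounded, equivariant and alternating cocycle which is harmonic in each variable. We obtain a linear map
$$\Phi\colon E^m\to H^2_b(G,E)^n,\qquad(\zeta_1,\dots,\zeta_m)\mapsto([\omega_1],\dots,[\omega_n]).$$

We claim that $\Phi$ is injective. If all classes $[\omega_a]$ vanish, then all cocycles $\omega_a$ vanish by Lemma \ref{harmonic}. Hence, for every $j$,
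$$0=\sum_{a=1}^n\omega_a(\sigma_{aj})=\sum_{i=1}^m\phi_{ij}\cdot\zeta_i ,
\qquad\text{and so}\qquad\|\zeta_j\|\leq\frac1{2m}\sum_{i=1}^m\|\zeta_i\| .$$
Summing over $j$ shows that all $\zeta_j$ are zero, as claimed. If $E\neq0$, it follows that $\dim H^2_b(G,E)\geq m/n$. Since $n$ does not depend on $m$, this proves (i).

For $E=\ell^2G$, the map $\Phi$ is $LG$-linear. If $\zeta_i=\delta_eT_i$ with $T_i\in LG$, then $\omega_a=\sum_i\omega_{h_a,h'_i}T_i$, which is the coboundary of $\sum_i\alpha_{h_a,h'_i}T_i$. Thus $\Phi$ restricts to an embedding of $LG$-modules
\begin{equation} \label{embedding}
(LG)^m\hookrightarrow EH^2_b(G,\ell^2G)^n .
\end{equation}
Hence $\dim_{LG}EH^2_b(G,\ell^2G)\geq m/n$ for all $m$. Together with \eqref{sequence}, this proves (ii).

In general, averaging over the finite group $N$ gives natural isomorphisms
$$H^*(G,E)\cong H^*(G/N,E^N)\qquad\text{and}\qquad H^*_b(G,E)\cong H^*_b(G/N,E^N),$$
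which are compatible with the comparison maps. Since $(\ell^2G)^N\cong\ell^2(G/N)$, the non-amenable group $G/N$ satisfies $H^1(G/N,\ell^2(G/N))\neq0$, and the argument above applies to it. The weak-$*$ closed subspace $E^N$ is an admissible $G/N$-module, so (i) follows. For (ii), note that $L(G/N)\cong p_NLG$, where $p_N=|N|^{-1}\sum_{g\in N}g$ is a central projection of trace $1/|N|$. So \eqref{embedding} for $G/N$ is an embedding of $(p_NLG)^m$ into $EH^2_b(G,\ell^2G)^n$. This gives $\dim_{LG}EH^2_b(G,\ell^2G)\geq m/(n|N|)$ for all $m$.
\end{proof}

\section{Applications} \label{appl}

\subsection{The two classes of negatively curved groups}

\begin{corollary} \label{inclusion}
A countable group $G$ belongs to $\Dreg$ if and only if the comparison map $H^2_b(G,\ell^2G)\to H^2(G,\ell^2G)$ is not injective. In particular, $\Dreg\subset\Creg$.
\end{corollary}
\begin{proof}
By \eqref{sequence}, we have
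$$\dim_{LG}QH^1(G,\ell^2G)=\bone(G)+\dim_{LG}EH^2_b(G,\ell^2G).$$
If the first summand is positive, then so is the second by Theorem \ref{main}. Hence $G\in\Dreg$ if and only if $EH^2_b(G,\ell^2G)$ has positive dimension. This is equivalent to $EH^2_b(G,\ell^2G)\neq0$, since every non-zero submodule of $H^2_b(G,\ell^2G)$ has positive dimension \cite[Section 2]{thom}.
\end{proof}

\begin{remark}
Thom also suggested that $QH^1(G,\ell^2G)$ and $H^2_b(G,\ell^2G)$ always have dimension $0$ or $\infty$. Theorem \ref{main} confirms this whenever $\bone(G)>0$. We do not treat groups with $\bone(G)=0$, nor the reverse inclusion $\Creg\subset\Dreg$.
\end{remark}

\begin{remark}
The rigidity theorems of \cite{ms2} for products of torsion-free groups in $\Creg$ now apply as they stand to torsion-free groups with a positive first $\ell^2$-Betti number. Drimbe \cite{drimbe} obtained analogues of several of them for such groups by deformation/rigidity methods. Note also that $\bone>0$ is invariant under measure equivalence \cite{gab}. Hence $H^2_b(G,\R)$ is infinite-dimensional for every group $G$ which is measure equivalent to a non-abelian free group.
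\end{remark}

\subsection{Quasimorphisms and bounded generation}

Let $Q(G)$ be the space of homogeneous quasimorphisms $G\to\R$. Recall that $EH^2_b(G,\R)\cong Q(G)/{\rm Hom}(G,\R)$. The case of trivial coefficients has consequences in which bounded cohomology no longer appears.

\begin{corollary} \label{quasi}
Let $G$ be a countable group which has a quotient with a positive first $\ell^2$-Betti number. Then at least one of the spaces $Q(G)/{\rm Hom}(G,\R)$ and $H_2(G,\Q)$ is infinite-dimensional.
\end{corollary}
\begin{proof}
A surjective homomorphism induces an injection in second bounded cohomology with real coefficients \cite{bouarich}. So $H^2_b(G,\R)$ is infinite-dimensional by Theorem \ref{main}. Hence either the kernel or the target of the comparison map to $H^2(G,\R)={\rm Hom}(H_2(G,\Q),\R)$ is infinite-dimensional.
\end{proof}

A subset \emph{boundedly generates} $G$ if the corresponding word metric on $G$ is bounded. Bounded generation by finitely many amenable subgroups forces $\bone(G)=0$, see \cite{petthom,thom}. We can allow all commutators and all torsion elements, at the price of a condition on the Schur multiplier.

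\begin{corollary} \label{bdgen}
Let $G$ be a countable group with $\dim H_2(G,\Q)<\infty$. Assume that $G$ is boundedly generated by its commutators, its torsion elements and finitely many cyclic subgroups. Then every quotient of $G$ has vanishing first $\ell^2$-Betti number.
\end{corollary}
\begin{proof}
A homogeneous quasimorphism is bounded on commutators and vanishes on torsion elements. If it also vanishes on the given cyclic subgroups, then it is bounded on $G$, and hence zero. Thus $Q(G)$ is finite-dimensional, and Corollary \ref{quasi} applies.
\end{proof}

\begin{remark}
The torsion groups of \cite{osin09,lueckosin} show that the condition on $H_2(G,\Q)$ is needed. Read the other way, Corollary \ref{bdgen} says that every torsion group and every uniformly perfect group with a positive first $\ell^2$-Betti number has a Schur multiplier of infinite rank.
\end{remark}

\subsection{Reflexive coefficients}

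Theorem \ref{main} has content even for the free group $F_2$. The following statement was proved for uniformly convex modules in \cite{bbf}, and we follow the reduction to $F_2$ which is used there.

\begin{corollary}
Let $G$ be a countable acylindrically hyperbolic group with largest finite normal subgroup $K$. Let $E$ be a reflexive or separable dual Banach $G$-module with $E^K\neq0$. Then $EH^2_b(G,E)$ is infinite-dimensional.
\end{corollary}
\begin{proof}
Since $E^K$ is a direct summand of $E$, we may assume that $K$ acts trivially. By \cite{dgo}, the group $G$ contains a hyperbolically embedded subgroup $F_2\times K$. By \cite{hullosin}, every quasi-1-cocycle on a hyperbolically embedded subgroup agrees, up to a bounded map, with the restriction of a quasi-1-cocycle on $G$. Since $H^2(F_2,E)=0$, every class in $H^2_b(F_2,E)$ is represented by the coboundary of a quasi-1-cocycle. We can pull the latter back to $F_2\times K$ and extend it to $G$. Hence the restriction map $EH^2_b(G,E)\to H^2_b(F_2,E)$ is surjective. Its target is infinite-dimensional by Theorem \ref{main}, as $\bone(F_2)=1$.
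\end{proof}

\end{document}
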